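\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=red, urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ctn}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{qst}[thm]{Question}

\newcommand{\ep}{\varepsilon}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\N}{{\mathbb{Z}}_{>0}}
\newcommand{\Nz}{{\mathbb{Z}}_{\geq 0}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\fh}{{\mathfrak{h}}}
\newcommand{\U}{{\operatorname{U}}}
\newcommand{\SU}{{\operatorname{SU}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\cer}{{\operatorname{cer}}}
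\newcommand{\End}{{\operatorname{End}}}
\newcommand{\Hom}{{\operatorname{Hom}}}
\newcommand{\rank}{{\operatorname{rank}}}
\newcommand{\Tr}{{\operatorname{Tr}}}
\newcommand{\sa}{{\mathrm{sa}}}
\newcommand{\andeqn}{\qquad\mbox{and}\qquad}

\title[Exponential rank of simple C*-algebras]{The exponential rank of a
simple C*-algebra can be infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05; Secondary 46L80, 58E10.}

\begin{document}

\begin{abstract}
We construct a simple separable unital AH~algebra $A$, with a unique tracial
state, whose exponential rank is infinite. For every $k$, some unitary in the
identity component has distance at least $1$ from all products of $k$
exponentials, and the same is true in every nonzero unital corner of every
matrix algebra over~$A$. In the other direction, let $B$ be the limit of a
unital AH~system with finite dimension-rank ratio~$\delta$. Then
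$\cer(B)\leq\lfloor\delta\rfloor+3$, whether or not $B$ is simple. This
estimate has the correct order of growth. For every $k\in\N$, we construct a
simple separable unital AH~algebra $B$, with a unique tracial state, such that:
\begin{enumerate}
\item $B$ is the limit of a system with dimension-rank ratio $4k$.
\item $k+1\leq\cer(B)\leq 4k+3$.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sec_Intro}

In a von Neumann algebra, every unitary has a selfadjoint logarithm. In a
unital C*-algebra $A$, a unitary in the identity component $\U_0(A)$ is in
general only a finite product of exponentials of selfadjoint elements. The
exponential rank $\cer(A)$, introduced by Phillips and Ringrose~\cite{PR91},
counts the factors which are needed. Its possible values are
$1<1+\ep<2<2+\ep<\cdots<\infty$, where $k+\ep$ indicates that products of $k$
exponentials are dense. Together with exponential length~\cite{Rin92}, it has
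been a standard tool in the classification of C*-algebras and of their
homomorphisms.

Phillips showed in~\cite{Ph94a} that algebras of the form $C(X,M_n)$ can have
arbitrarily large exponential rank. The known results for simple algebras
point the other way. One has $\cer(A)\leq1+\ep$ for algebras of real rank zero
\cite{Lin93}, hence for purely infinite simple algebras, for simple direct
limits of sums of algebras $C(X,M_n)$ with bounded dimension \cite{Ph94b}, and
for a large class of simple $\mathcal{Z}$-stable algebras \cite{Lin14}. The
work of the 1990s, surveyed in~\cite{Ph94c}, left open whether simplicity
alone bounds the exponential rank. We know of no earlier example of a simple
C*-algebra with $\cer(A)>1+\ep$.

We show that there is no such bound. In Theorem~\ref{T_Infinite} we obtain a
simple separable unital AH~algebra $A$, with a unique tracial state, such that
\[
\cer\big(qM_s(A)q\big)=\infty
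\]
for all $s\in\N$ and all nonzero projections $q\in M_s(A)$. The obstruction
persists if one allows exponentials of arbitrary elements and errors of any
size less than~$1$.

We also determine, up to a constant factor, how fast the exponential rank can
grow with the dimension. If $E$ is a vector bundle of rank $N$ over a compact
metrizable space $X$, then its algebra of endomorphisms satisfies
\[
\cer\big(\End(X,E)\big)\leq\frac{\dim(X)}{N}+3.
\]
(See Corollary~\ref{C_Homog}.) Bounds for homogeneous algebras, including
uniform ones when $N$ is sufficiently large in terms of $\dim(X)$, go back
to~\cite{Ph94a}. The point here is that the bound is explicit and depends only
on the ratio. It therefore passes to direct limits: an AH~system with
dimension-rank ratio $\delta$ has a limit of exponential rank at most
$\lfloor\delta\rfloor+3$ (Theorem~\ref{T_AH}). In Theorem~\ref{T_Finite} we
give, for every $k$, a simple limit $A$ with $\delta=4k$ and
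\[
k+1\leq\cer(A)\leq4k+3.
\]
Thus the exponential rank takes infinitely many finite values on simple
C*-algebras.

The lower bounds are formulated in parallel with an argument of Asadi-Vasfi. For a strictly
approximately inner action $\alpha$ of a finite group $G$ on $B$, Lemma~3.15
of~\cite{AV20} provides bounded unital linear maps $C^*(G,B,\alpha)\to B$
which fix $B$ and are almost multiplicative on a given finite set. In
Proposition~3.16 of~\cite{AV20}, such an approximate retraction is applied to
an element which implements a Cuntz subequivalence in the large algebra, and
produces one in the small algebra. We do the same with the exponents in a
factorization of a unitary. For us, the large algebra is a simple direct limit
and the small one is a homogeneous building block. A simple
infinite-dimensional algebra has no finite-dimensional representations, so the
parallel is not exact. We limit the number of elements on which the map is
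almost multiplicative, and we pull the building block back along a map of
degree one, which depends on these elements.

The direct systems are of the kind introduced by Villadsen in~\cite{Vil99}. As
in Construction~5.8 of~\cite{AV20}, the point evaluations carry a twist, which
here is a line bundle instead of a group representation. The use of
characteristic classes to carry features of a building block into a simple
limit is due to Villadsen. It was recently developed further by Elliott, Li,
and Niu~\cite{ELN26}, who found a simple algebra which is not singly
generated, and by Toms~\cite{Tom26}, whose matrix trapping method gives a
simple algebra which is not $K_1$-injective. These two papers are the closest
in method to our lower bound, and we do not claim this general principle as
new. What has to be found in our case is an obstruction to short
factorizations which survives every map of degree one.

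The upper bound comes from shortening broken geodesics in $\SU(N)$. The finite
dimensional model of the path space and the computation of the index are
classical \cite{Bot56, Mil63}, and finite dimensional approximations of path
spaces were used to bound the width of homotopies in~\cite{CS80}. We combine
two facts. The gradient flow of the Hilbert-Schmidt energy does not increase
the speed measured in the operator norm, and a geodesic with large speed in
that norm has large index.

Section~\ref{Sec_Prelim} contains background. The approximate retractions are
constructed in Section~\ref{Sec_Retr}. Section~\ref{Sec_Lower} and
Section~\ref{Sec_Upper} contain the lower and the upper bound, the examples
are in Section~\ref{Sec_Ex}, and Section~\ref{Sec_Open} lists some questions.

\section{Preliminaries}\label{Sec_Prelim}

We fix terminology and record the facts about exponentials, flows, and general
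position which will be needed.

\begin{ntn}
For a unital C*-algebra $A$, we write $A_{\sa}$ for its selfadjoint part and
$\U_0(A)$ for the identity component of its unitary group. Vector bundles are
complex and Hermitian, and have constant nonzero rank. If $E$ is a vector
bundle over a compact metrizable space $X$, then $\End(X,E)$ is the C*-algebra
of continuous endomorphisms of~$E$. A bundle and its pullback along a
coordinate projection are denoted by the same letter. Homology and cohomology
are singular, with rational coefficients.
\end{ntn}

The following definition comes from~\cite{PR91}.

\begin{dfn}
Let $A$ be a unital C*-algebra and let $k\in\N$. We write $\cer(A)\leq k$ if
the set
\[
\big\{e^{ih_1}e^{ih_2}\cdots e^{ih_k}\colon h_1,\ldots,h_k\in A_{\sa}\big\}
\]
is equal to $\U_0(A)$, and $\cer(A)\leq k+\ep$ if it is dense in $\U_0(A)$.
The \emph{exponential rank} $\cer(A)$ is the least of the symbols
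$1<1+\ep<2<2+\ep<\cdots$ for which the corresponding condition holds, and is
$\infty$ if there is none.
\end{dfn}

The next lemma is the usual relation between length and rank;
see~\cite{Rin92}.

\begin{lem}\label{L_Short}
Let $A$ be a unital C*-algebra, let $q\in\N$, and let $\mu\in[0,\pi)$. Suppose
$b_1,\ldots,b_p\in A_{\sa}$ satisfy $\sum_j\|b_j\|\leq q\mu$. Then there are
$h_1,\ldots,h_q\in A_{\sa}$, of norm at most $\mu$, such that
$e^{ib_1}\cdots e^{ib_p}=e^{ih_1}\cdots e^{ih_q}$.
\end{lem}

\begin{proof}
By splitting factors as $e^{ib}=e^{itb}e^{i(1-t)b}$ and regrouping, we reduce
to $q=1$. Represent $A$ faithfully and unitally on a Hilbert space. The
unitary $e^{ib_j}$ moves each point of the unit sphere through a spherical
distance at most $\|b_j\|$. So $v=e^{ib_1}\cdots e^{ib_p}$ moves each point
through a distance at most $\mu$, whence $\frac12(v+v^*)\geq\cos(\mu)$. The
spectrum of $v$ is therefore contained in $\{e^{it}\colon|t|\leq\mu\}$, and
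functional calculus gives $h_1$.
\end{proof}

The following is a variant of Definition~2.1 of~\cite{Tom06}, with the lower
limit in place of the upper limit.

\begin{dfn}
A \emph{unital AH~system} is a direct system $(A_n)_{n\in\Nz}$ with unital
maps, in which each $A_n$ is a finite direct sum
$\bigoplus_j\End(X_{n,j},E_{n,j})$. Its \emph{dimension-rank ratio} is
\[
\liminf_{n\to\infty}\,\max_j\frac{\dim(X_{n,j})}{\rank(E_{n,j})}.
\]
\end{dfn}

We need two results from dynamics. The first is due to
\L{}ojasiewicz~\cite{Loj84}. The second is part of the center-stable manifold
theorem, Theorem~III.7 of~\cite{Shu87}.

\begin{thm}\label{T_Loj}
Let $f$ be a real analytic function on a real analytic Riemannian manifold.
Every forward trajectory of $-\operatorname{grad}(f)$ which remains in a
compact set converges to a critical point of~$f$.
\end{thm}

\begin{thm}\label{T_CS}
Let $\Phi$ be a $C^1$ diffeomorphism between open subsets of a
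finite-dimensional real vector space, and let $x$ be a fixed point of $\Phi$.
Let $\nu$ be the number of eigenvalues of $D\Phi(x)$ of absolute value greater
than $1$, counted with multiplicity. Then there are an open neighborhood $O$
of $x$ and a $C^1$ submanifold $W$ of codimension $\nu$ such that every point
whose forward orbit is contained in $O$ belongs to $W$.
\end{thm}

\begin{lem}\label{L_GenPos}
Let $X$ be a compact metrizable space with $\dim(X)\leq d$. Let $V$ be a
finite-dimensional real normed space, and let $C$ be a compact subset of a
$C^1$ submanifold of $V$ of codimension greater than $d$. Then the functions
whose range is disjoint from $C$ form a dense open subset of $C(X,V)$.
\end{lem}

\begin{proof}
Openness is clear. Using the nerve of a fine open cover, we can approximate a
given function by one whose range is contained in a finite union $\Delta$ of
affine simplices of dimension at most $d$. The set $C-\Delta$ is covered by
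finitely many $C^1$ images of manifolds of dimension less than $\dim(V)$, so
it has measure zero. Now add a small constant which is not in $C-\Delta$.
\end{proof}

\section{Approximate retractions onto building blocks}\label{Sec_Retr}

In this section, we describe a family of simple AH~algebras. We then show that
each of them admits approximate retractions onto its building blocks, after a
change of base of degree one.

The following is a version of the construction in~\cite{Vil99}.

\begin{ctn}\label{Ctn}
Let $X_0$ be a closed connected smooth manifold, possibly a point. Let $E_0$
be a vector bundle over $X_0$, and let $(K_n)_{n\in\Nz}$ be a sequence in
$\N$.
\begin{enumerate}
\item\label{Ctn_1}
Set $r_n=2^n\,\rank(E_0)$, and let $H_n$ be the tautological line bundle over
$\CP^{K_n}$. Define
\[
X_{n+1}=X_n\times\CP^{K_n}\andeqn
E_{n+1}=E_n\oplus(\C^{r_n}\otimes H_n).
\]
Thus $E_n$ is a bundle of rank $r_n$ over $X_n$. Set $A_n=\End(X_n,E_n)$.
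\item\label{Ctn_2}
Choose $x_m\in X_m$ for $m\in\Nz$ so that, for every $n$, the images in $X_n$
of the points $x_m$ with $m\geq n$ are dense. (One can take the images of the
terms of a dense sequence in $X_0\times\prod_n\CP^{K_n}$, since this space has
no isolated points.) Identify the fiber of $E_m$ at $x_m$ unitarily with
$\C^{r_m}$.
\item\label{Ctn_3}
Define an injective unital homomorphism $\varphi_n\colon A_n\to A_{n+1}$ by
\[
\varphi_n(a)(x,y)=a(x)\oplus\big(a(x_n)\otimes1_{(H_n)_y}\big)
\]
for $x\in X_n$ and $y\in\CP^{K_n}$.
\item
Let $A$ be the direct limit. We regard each $A_n$ as a subalgebra of $A$.
\end{enumerate}
\end{ctn}

\begin{lem}\label{L_Basic}
Keep the notation of Construction~\ref{Ctn}.
\begin{enumerate}
\item\label{L_Basic_1}
The algebra $A$ is simple and has a unique tracial state.
\item\label{L_Basic_2}
Let $q\in M_s(A)$ be a nonzero projection. Then there is $n_0\in\Nz$ such that
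$qM_s(A)q$ is isomorphic to an algebra given by Construction~\ref{Ctn}, with
the sequence $(K_{n_0+n})_{n\in\Nz}$ in place of $(K_n)_{n\in\Nz}$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove~(\ref{L_Basic_1}). A nonzero ideal of $A$ contains a nonzero element
$a$ of some $A_n$. Choose $m\geq n$ such that $a$ does not vanish at the image
of $x_m$ in $X_n$. The image of $a$ in $A_{m+1}$ vanishes nowhere, so it
generates $A_{m+1}$ as an ideal. Thus $A$ is simple.

A unital direct limit of algebras with tracial states has a tracial state. For
$a\in A_n$ and $m\geq n$, the normalized trace of the image of $a$ in $A_m$,
as a function on $X_m$, is the sum of a constant and a function bounded by
$2^{n-m}\|a\|$. Every tracial state on $A_m$ is an average of normalized fiber
traces. So two tracial states on $A$ differ at $a$ by at most
$2^{n-m+1}\|a\|$. Let $m\to\infty$.

To prove~(\ref{L_Basic_2}), we may assume that $q\in M_s(A_{n_0})$ for some
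$n_0$. For $n\geq n_0$, let $Q_n\subset E_n^{\oplus s}$ be the range of the
image of $q$ in $M_s(A_n)$. Then $qM_s(A_n)q=\End(X_n,Q_n)$ and
$Q_{n+1}=Q_n\oplus((Q_n)_{x_n}\otimes H_n)$. The connecting maps have the form
in Construction~\ref{Ctn}(\ref{Ctn_3}). So we can start the construction from
$X_{n_0}$ and $Q_{n_0}$.
\end{proof}

The changes of base which occur are of the following kind.

\begin{dfn}\label{D_Cob}
Let $S$ be a closed connected oriented smooth manifold. A \emph{degree one
cobordism over $S$} consists of a compact oriented smooth manifold $Z$ of
dimension $\dim(S)+1$ and a continuous map $\rho\colon Z\to S\times[0,1]$,
with first coordinate $\rho_S$, such that:
\begin{enumerate}
\item
The boundary of $Z$ is the union of $Z_0=\rho^{-1}(S\times\{0\})$ and
$Z_1=\rho^{-1}(S\times\{1\})$.
\item
If $Z_0$ and $Z_1$ are oriented so that $\partial Z=Z_1-Z_0$, then
$(\rho_S)_*[Z_0]=[S]$.
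\end{enumerate}
\end{dfn}

In this situation, $[Z_0]$ and $[Z_1]$ have the same image in the homology
of~$Z$. The manifold $Z$ need not be connected.

The next theorem is our counterpart of Lemma~3.15 of~\cite{AV20}.

\begin{thm}\label{T_Retr}
Keep the notation of Construction~\ref{Ctn}. Let $n\in\Nz$ and $l\in\N$
satisfy
\begin{equation}\label{Eq_Growth}
K_j\geq l\,r_nr_j\qquad\mbox{for all $j\geq n$.}
\end{equation}
Let $S$ be a closed connected oriented smooth manifold, and let
$\iota\colon S\times[0,1]\to X_n$ be continuous. Then for all
$b_1,\ldots,b_l\in A_{\sa}$ and every $\ep>0$, there are a degree one
cobordism $(Z,\rho)$ over $S$ and a unital completely positive map
\[
\psi\colon A\to\End\big(Z,(\iota\circ\rho)^*E_n\big)
\]
such that:
\begin{enumerate}
\item\label{T_Retr_1}
$\psi(a)=a\circ\iota\circ\rho$ for all $a\in A_n$.
\item\label{T_Retr_2}
$\|\psi(b_\nu c)-\psi(b_\nu)\psi(c)\|\leq\ep\|c\|$ for $\nu=1,\ldots,l$ and
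all $c\in A$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $m>n$ and $b_1',\ldots,b_l'\in(A_m)_{\sa}$ with
$\|b_\nu-b_\nu'\|<\frac{\ep}{3}$ for all $\nu$. For each $j$, restriction to a
slice $X_j\times\{y\}$ of $X_{j+1}$, followed by compression to $E_j$, is a
conditional expectation from $A_{j+1}$ onto $A_j$. The compositions of these
maps extend by continuity to a conditional expectation
$\Theta\colon A\to A_m$.

We have
\[
X_m=X_n\times\prod_{j=n}^{m-1}\CP^{K_j}\andeqn E_m=E_n\oplus R,
\quad\mbox{where}\quad R=\bigoplus_{j=n}^{m-1}H_j^{\oplus r_j}.
\]
Let $e\in A_m$ be the projection onto $E_n$. Set $N_j=l\,r_nr_j$.
By~(\ref{Eq_Growth}), we can regard $P=\prod_{j=n}^{m-1}\CP^{N_j}$ as a
submanifold of $\prod_{j=n}^{m-1}\CP^{K_j}$. Set $Y=S\times[0,1]\times P$, and
pull all bundles and sections back to $Y$ along the product of $\iota$ and
this inclusion.

Consider the bundle $V=\Hom(E_n,R)^{\oplus l}$ over $Y$. Its complex rank is
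$\sum_jN_j$, the complex dimension of $P$. Its restriction to a slice
$\{(y,t)\}\times P$ is isomorphic to $\bigoplus_jH_j^{\oplus N_j}$. The Euler
class of this restriction is $\prod_jc_1(H_j)^{N_j}$, and we orient $P$ so
that this class takes the value $1$ on $[P]$.

The elements $(1-e)b_\nu'e$, for $\nu=1,\ldots,l$, are the components of a
continuous section of $V$. Give $V$ a smooth structure. Choose a smooth
section $\sigma$ whose components are uniformly within $\frac{\ep}{3}$ of
these, and such that both $\sigma$ and $\sigma|_{\partial Y}$ are transverse
to the zero section. Let $Z$ be the zero set of $\sigma$, and let
$\rho\colon Z\to S\times[0,1]$ be the projection. Then
\begin{equation}\label{Eq_OffDiag}
\|[eb_\nu'(1-e)](z)\|=\|[(1-e)b_\nu'e](z)\|<\frac{\ep}{3}
\qquad\mbox{for $z\in Z$ and $\nu=1,\ldots,l$.}
\end{equation}

We claim that $(Z,\rho)$ is a degree one cobordism over $S$. By
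transversality, $Z$ is a compact manifold of dimension $\dim(S)+1$ with
boundary $Z\cap\partial Y=Z_0\cup Z_1$. Orient $Y$ so that its boundary is
$(S\times\{1\}\times P)-(S\times\{0\}\times P)$. The complex orientation of
$V$ then orients $Z$, $Z_0$, and $Z_1$, with $\partial Z=Z_1-Z_0$. The class
of $Z_0$ in $S\times\{0\}\times P$ is Poincar\'e dual to the Euler class
$\chi$ of the restriction of $V$. For $\omega\in H^{\dim(S)}(S)$, we therefore
get, using the K\"unneth formula and the orientation of $P$ at the second
step,
\[
\langle\rho_S^*(\omega),[Z_0]\rangle
=\langle(\omega\times1)\cup\chi,[S\times P]\rangle
=\langle\omega,[S]\rangle.
\]
The claim follows.

Define $\psi(c)=[e\Theta(c)e]|_Z$ for $c\in A$. This map is unital and
completely positive. Part~(\ref{T_Retr_1}) follows from
Construction~\ref{Ctn}(\ref{Ctn_3}). Since
$\Theta(b_\nu'c)=b_\nu'\Theta(c)$, we have
\[
\psi(b_\nu'c)-\psi(b_\nu')\psi(c)=[eb_\nu'(1-e)\Theta(c)e]|_Z.
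\]
By~(\ref{Eq_OffDiag}), this element has norm at most $\frac{\ep}{3}\|c\|$.
Replacing $b_\nu'$ with $b_\nu$ changes each of the two terms on the left by
at most $\frac{\ep}{3}\|c\|$. This proves~(\ref{T_Retr_2}).
\end{proof}

\section{A lower bound for the exponential rank}\label{Sec_Lower}

We first check that approximate retractions almost preserve products of
exponentials. We then find a unitary which has no short factorization over any
degree one cobordism, and combine the two facts.

\begin{lem}\label{L_Exp}
Let $\psi\colon A\to B$ be a unital linear contraction between unital
C*-algebras. Let $\delta>0$, and let $a_1,\ldots,a_k\in A$ satisfy
$\|\psi(a_jc)-\psi(a_j)\psi(c)\|\leq\delta\|c\|$ for all $j$ and all $c\in A$.
Then
\[
\big\|\psi(e^{a_1}\cdots e^{a_k})-e^{\psi(a_1)}\cdots e^{\psi(a_k)}\big\|
\leq k\delta\exp\Big(\sum_{j=1}^k\|a_j\|\Big).
\]
\end{lem}

\begin{proof}
Induction on $p\in\N$ gives
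\[
\|\psi(a_j^pc)-\psi(a_j)^p\psi(c)\|\leq p\delta\|a_j\|^{p-1}\|c\|.
\]
Summing the exponential series, we get
$\|\psi(e^{a_j}c)-e^{\psi(a_j)}\psi(c)\|\leq\delta e^{\|a_j\|}\|c\|$. Apply
this for $j=1,\ldots,k$ in turn, with $c=e^{a_{j+1}}\cdots e^{a_k}$.
\end{proof}

The loop space of $\GL_r(\C)$ has a cohomology class of degree $2$ with no
vanishing power, while the factorizations of $1$ into $k$ exponentials form a
finite-dimensional space. The following proposition plays these facts against
each other. When $Z=S\times[0,1]$, it recovers the result of
Phillips~\cite{Ph94a} that the algebras $C(X,M_r)$ have unbounded exponential
rank, and the argument is in the same spirit.

\begin{prp}\label{P_Top}
Let $k,r\in\N$ with $r\geq2$. Set $m=2kr^2$ and $S=(S^2)^m$. Then there is
$v\in\U_0\big(C(S\times[0,1],M_r)\big)$ such that, for every degree one
cobordism $(Z,\rho)$ over $S$ and all $a_1,\ldots,a_k\in C(Z,M_r)$, we have
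\[
\|v\circ\rho-e^{a_1}\cdots e^{a_k}\|\geq1.
\]
\end{prp}

\begin{proof}
Let $\theta\in H^3(\GL_r(\C))$ be the standard primitive generator. Its
restriction to $\SU(2)$ is nonzero. By a \emph{family of loops} on a space $T$
we mean a continuous map $w\colon T\times[0,1]\to\GL_r(\C)$ which is equal to
$1$ on $T\times\{0,1\}$. We regard $w$ as a map on $T\times S^1$, and define
\[
\kappa(w)=w^*(\theta)/[S^1]\in H^2(T)
\]
by the slant product. This class is natural in $T$. Since $\theta$ is
primitive, pointwise products and inverses satisfy
\begin{equation}\label{Eq_Add}
\kappa(w_1w_2)=\kappa(w_1)+\kappa(w_2)\andeqn\kappa(w^{-1})=-\kappa(w).
\end{equation}

Choose a family of loops $\gamma$ on $S^2$, with values in
$\SU(2)\subset\U(r)$, for which the map $S^2\times S^1\to\SU(2)$ has degree
one. Then $\kappa(\gamma)\neq0$. Define
\[
v(y,t)=\gamma(y_1,t)\gamma(y_2,t)\cdots\gamma(y_m,t)
\]
for $y=(y_1,\ldots,y_m)\in S$ and $t\in[0,1]$. The unitaries
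$(y,t)\mapsto v(y,st)$, for $s\in[0,1]$, connect $1$ to $v$. Also, $v$ is a
family of loops on $S$. By~(\ref{Eq_Add}), $\kappa(v)$ is the sum of the
pullbacks of $\kappa(\gamma)$ along the $m$ coordinate projections. Hence
\begin{equation}\label{Eq_Nonzero}
\langle\kappa(v)^m,[S]\rangle\neq0.
\end{equation}

For $a=(a_1,\ldots,a_k)\in(M_r)^k$, write $\Pi(a)=e^{a_1}\cdots e^{a_k}$. If
$g\in\U(r)$ and $\|\Pi(a)-g\|<1$, then $\|g^*\Pi(a)-1\|<1$, so
\[
p(a,g,s)=\Pi(sa)\big[(1-s)1+sg^*\Pi(a)\big]^{-1},\qquad s\in[0,1],
\]
is a path in $\GL_r(\C)$ from $1$ to $g$. It depends continuously on $(a,g)$.
In particular, $\lambda(a,s)=p(a,1,s)$ is a family of loops on
\[
O=\big\{a\in(M_r)^k\colon\|\Pi(a)-1\|<1\big\}.
\]
Set $D=kr^2$. Since $O$ is an open subset of $\R^{2D}$, we have
$H^{2D}(O)=0$. Therefore
\begin{equation}\label{Eq_Nil}
\kappa(\lambda)^D=0.
\end{equation}

Now suppose that $(Z,\rho)$ is a degree one cobordism over $S$, and that
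$a\colon Z\to(M_r)^k$ is continuous and satisfies
$\|\Pi(a(z))-v(\rho(z))\|<1$ for all $z\in Z$. Define a family of loops on $Z$
by
\[
w(z,s)=v(y,st)\,p\big(a(z),v(y,t),s\big)^{-1},
\qquad\mbox{where $(y,t)=\rho(z)$.}
\]
Set $\xi=\kappa(w)$ and $\eta=\rho_S^*(\kappa(v))$, both in $H^2(Z)$. The
function $a$ maps $Z_0\cup Z_1$ into $O$. For $z\in Z_0$ we have
$w(z,s)=\lambda(a(z),s)^{-1}$, and for $z\in Z_1$ we have
$w(z,s)=v(\rho_S(z),s)\lambda(a(z),s)^{-1}$. So, by~(\ref{Eq_Add})
and~(\ref{Eq_Nil}),
\begin{equation}\label{Eq_Ends}
\xi^D|_{Z_0}=0\andeqn(\eta-\xi)^D|_{Z_1}=0.
\end{equation}

Let $\zeta\in H_{2m}(Z)$ be the common image of $[Z_0]$ and $[Z_1]$.
By~(\ref{Eq_Ends}), every class of degree $2m$ which is a multiple of $\xi^D$
or of $(\eta-\xi)^D$ vanishes on $\zeta$. Since $m=2D$, each term in the
binomial expansion of $\eta^m=(\xi+(\eta-\xi))^m$ is such a class. Therefore,
using Definition~\ref{D_Cob} at the second step,
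\[
0=\langle\eta^m,\zeta\rangle=\langle\kappa(v)^m,[S]\rangle.
\]
This contradicts~(\ref{Eq_Nonzero}).
\end{proof}

We can now pull a factorization back from the direct limit.

\begin{thm}\label{T_Lower}
Keep the notation of Construction~\ref{Ctn}. Let $k,l\in\N$ and $n\in\Nz$
satisfy
\[
r_n\geq2,\qquad\dim(X_n)\geq6kr_n^2+1,\andeqn
K_j\geq l\,r_nr_j\quad\mbox{for all $j\geq n$.}
\]
Then there is $u\in\U_0(A_n)$ such that
\[
\|u-e^{a_1}\cdots e^{a_k}\|\geq1
\]
whenever $a_1,\ldots,a_k$ lie in the complex linear span of some $l$
selfadjoint elements of~$A$. In particular, if $l\geq k$ then
$\cer(A)\geq k+1$.
\end{thm}

\begin{proof}
Let $m$, $S$, and $v$ be as in Proposition~\ref{P_Top}, with $r=r_n$. The
space $S\times[0,1]$ embeds in $\R^{3m+1}$, and $3m+1\leq\dim(X_n)$. So there
is an embedding $\iota$ of $S\times[0,1]$ into a coordinate ball of $X_n$. Fix
a unitary trivialization of $E_n$ over this ball. Then $a\mapsto a\circ\iota$
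is a surjective homomorphism $A_n\to C(S\times[0,1],M_r)$. Since $v$ is in the
identity component, it lifts to some $u\in\U_0(A_n)$.

Suppose that $a_1,\ldots,a_k$ are in the span of $b_1,\ldots,b_l\in A_{\sa}$
and that
\begin{equation}\label{Eq_Close}
\beta=\|u-e^{a_1}\cdots e^{a_k}\|<1.
\end{equation}
Choose $\delta>0$ such that
$k\delta\exp\big(\sum_j\|a_j\|\big)<1-\beta$. Theorem~\ref{T_Retr}, applied
with a sufficiently small $\ep$, provides a degree one cobordism $(Z,\rho)$
over $S$ and a unital completely positive map $\psi\colon A\to C(Z,M_r)$ such
that $\psi(u)=v\circ\rho$ and the hypothesis of Lemma~\ref{L_Exp} holds. Using
that lemma and~(\ref{Eq_Close}) at the first step, we get
\[
\big\|v\circ\rho-e^{\psi(a_1)}\cdots e^{\psi(a_k)}\big\|
\leq\beta+k\delta\exp\Big(\sum_{j=1}^k\|a_j\|\Big)<1.
\]
This contradicts Proposition~\ref{P_Top}.

For the last statement, take $a_j=ih_j$ with $h_j\in A_{\sa}$. We find that
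products of $k$ exponentials are not dense in $\U_0(A)$.
\end{proof}

\section{An upper bound for the exponential rank}\label{Sec_Upper}

In this section, we shorten a given factorization by a gradient flow, applied
in each fiber. The initial factorizations for which this fails form a set of
large codimension, and can be avoided by a small perturbation.

\begin{ntn}\label{N_Flow}
Fix $N,m\geq2$. Let $\fh$ be the space of selfadjoint elements of $M_N$ with
trace zero. For $h=(h_1,\ldots,h_m)\in\fh^m$, set $|h|=\max_j\|h_j\|$, and
define
\[
\cP=\{h\in\fh^m\colon|h|<1\}.
\]
Set $g_0=1$ and $g_j=e^{ih_1}\cdots e^{ih_j}$. The map
$h\mapsto(g_1,\ldots,g_m)$ is a real analytic diffeomorphism from $\cP$ onto
an open subset of $\SU(N)^m$. We use it to define a vector field on $\cP$ by
\begin{equation}\label{Eq_Field}
\dot g_j=ig_j(h_{j+1}-h_j)\quad\mbox{for $j=1,\ldots,m-1$,}
\andeqn\dot g_m=0.
\end{equation}
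Let $(\Phi_s)$ be its flow. The stationary points are the tuples
$(x,x,\ldots,x)$.
\end{ntn}

\begin{lem}\label{L_Flow}
Keep Notation~\ref{N_Flow}, and let $h\in\cP$.
\begin{enumerate}
\item\label{L_Flow_1}
The point $\Phi_s(h)$ is defined for all $s\geq0$, and $s\mapsto|\Phi_s(h)|$
is nonincreasing.
\item\label{L_Flow_2}
The flow preserves the product $e^{ih_1}\cdots e^{ih_m}$, and commutes with
simultaneous conjugation by $\U(N)$.
\item\label{L_Flow_3}
As $s\to\infty$, $\Phi_s(h)$ converges to a stationary point in $\cP$.
\end{enumerate}
\end{lem}

\begin{proof}
Part~(\ref{L_Flow_2}) is clear from~(\ref{Eq_Field}).

Consider any smooth curve in $\cP$ along which $g_m$ is constant. Write
$\dot g_j=ig_jy_j$ with $y_j\in\fh$, so that $y_0=y_m=0$. Differentiating
$e^{ih_j}=g_{j-1}^{-1}g_j$ gives
\begin{equation}\label{Eq_Var}
\int_0^1e^{-ith_j}\dot h_je^{ith_j}\,dt=y_j-e^{-ih_j}y_{j-1}e^{ih_j}.
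\end{equation}
Let $p\in\N$. Multiply by $h_j^{2p-1}$, take the trace, and sum over $j$. The
result is
\begin{equation}\label{Eq_Power}
\frac{1}{2p}\cdot\frac{d}{ds}\sum_{j=1}^m\Tr\big(h_j^{2p}\big)
=-\sum_{j=1}^{m-1}\Tr\big(\big(h_{j+1}^{2p-1}-h_j^{2p-1}\big)y_j\big).
\end{equation}

We prove~(\ref{L_Flow_1}). If $a=\sum_\alpha\alpha e_\alpha$ and
$b=\sum_\beta\beta f_\beta$ are spectral decompositions of selfadjoint
matrices, then
\[
\Tr\big((a^{2p-1}-b^{2p-1})(a-b)\big)
=\sum_{\alpha,\beta}(\alpha^{2p-1}-\beta^{2p-1})(\alpha-\beta)
\Tr(e_\alpha f_\beta)\geq0.
\]
Along the flow we have $y_j=h_{j+1}-h_j$ for $j=1,\ldots,m-1$. So,
by~(\ref{Eq_Power}), the quantity
$\big(\sum_j\Tr(h_j^{2p})\big)^{1/(2p)}$ is nonincreasing. Its limit as
$p\to\infty$ is $|h|$, which is therefore also nonincreasing. Thus the forward
trajectory remains in a compact subset of $\cP$, and exists for all $s\geq0$.

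To prove~(\ref{L_Flow_3}), identify a level set of $g_m$ with an open subset
of $\SU(N)^{m-1}$, with the Riemannian metric $\sum_j\Tr(y_j^2)$. The case
$p=1$ of~(\ref{Eq_Power}) says that~(\ref{Eq_Field}) is the negative gradient
of the real analytic function $\frac12\sum_j\Tr(h_j^2)$ on this level set. Now
use~(\ref{L_Flow_1}) and Theorem~\ref{T_Loj}.
\end{proof}

The next lemma is a discrete form of the classical computation of the index of
a geodesic in $\SU(N)$; compare \cite{Bot56, Mil63}. For $d\in\Nz$ and
$N\in\N$, set
\begin{equation}\label{Eq_L}
L(d,N)=\frac{2\pi\big(\lfloor d/2\rfloor+N-1\big)}{N}.
\end{equation}
Note that $L(d,N)\leq\pi\big(\frac{d}{N}+2\big)$.

\begin{lem}\label{L_Index}
Keep Notation~\ref{N_Flow}, and let $d\in\Nz$. Let $h=(x,\ldots,x)\in\cP$
satisfy $m\|x\|>L(d,N)$. Then the linearization of~(\ref{Eq_Field}) at $h$ has
at least $d+1$ strictly positive eigenvalues, counted with multiplicity.
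\end{lem}

\begin{proof}
We may assume that $mx$ is diagonal, with entries
$\lambda_1,\ldots,\lambda_N$, and that $|\lambda_1|=m\|x\|$. Describe tangent
vectors at $h$ by $\dot g_j=ig_jy_j$ as before. The linearization sends a
tangent vector with $y_m=0$ to the one with components
$\dot h_{j+1}-\dot h_j$ for $j=1,\ldots,m-1$ and last component zero. Here
$\dot h_j$ is determined by~(\ref{Eq_Var}).

Fix $b\in\{2,\ldots,N\}$ with $\lambda_b\neq\lambda_1$, and set
\[
\vartheta=\frac{\lambda_1-\lambda_b}{m}\andeqn
c=\frac{\vartheta/2}{\sin(\vartheta/2)}.
\]
Since $|\vartheta|<2$, we have $c>0$. Let $z_0,\ldots,z_m\in\C$ with
$z_0=z_m=0$. Let $y_j$ have $(1,b)$ entry $e^{-ij\vartheta/2}z_j$, the
conjugate of this as its $(b,1)$ entry, and all other entries zero.
By~(\ref{Eq_Var}), $\dot h_j$ is supported on the same two entries, and its
$(1,b)$ entry is
\[
c\,e^{-i(j-1)\vartheta/2}\big(z_j-e^{-i\vartheta/2}z_{j-1}\big).
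\]
So the $(1,b)$ entry of $\dot h_{j+1}-\dot h_j$ is
\[
c\,e^{-ij\vartheta/2}\big(z_{j+1}-2\cos(\vartheta/2)z_j+z_{j-1}\big).
\]
For $\nu=1,\ldots,m-1$, the complex multiples of $z_j=\sin(\pi\nu j/m)$
therefore give a real two-dimensional space of eigenvectors, with eigenvalue
\[
2c\big(\cos(\pi\nu/m)-\cos(\vartheta/2)\big).
\]
This number is strictly positive exactly when
$2\pi\nu<|\lambda_1-\lambda_b|$. Any $\nu\in\N$ satisfying this inequality is
less than $m$, and there are at least
$\frac{1}{2\pi}|\lambda_1-\lambda_b|-1$ such~$\nu$.

The spaces obtained from different pairs $(b,\nu)$ are linearly independent.
Let $I$ be the number of pairs which give a strictly positive eigenvalue.
Using $\sum_b\lambda_b=0$ at the second step and~(\ref{Eq_L}) at the third
step, we get
\[
I\geq\sum_{b=2}^N\Big(\frac{|\lambda_1-\lambda_b|}{2\pi}-1\Big)
\geq\frac{N|\lambda_1|}{2\pi}-(N-1)>\lfloor d/2\rfloor.
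\]
Hence $2I\geq2\lfloor d/2\rfloor+2\geq d+1$.
\end{proof}

The use of Theorem~\ref{T_CS} in the following lemma is the familiar argument
that gradient methods avoid saddle points; see, for example, \cite{LSJR16}.

\begin{lem}\label{L_Bad}
Keep Notation~\ref{N_Flow}, and let $d\in\Nz$. Then
\[
\cB=\Big\{h\in\cP\colon\lim_{s\to\infty}m|\Phi_s(h)|>L(d,N)\Big\}
\]
is contained in a countable union of $C^1$ submanifolds of $\fh^m$ of
codimension greater than~$d$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of stationary points in $\cB$. For $h\in\Sigma$,
Lemma~\ref{L_Index} shows that $D\Phi_1(h)$ has more than $d$ eigenvalues
greater than $1$. Let $O_h$ and $W_h$ be obtained from Theorem~\ref{T_CS} for
$\Phi_1$ at $h$. Choose a countable subset $\Sigma_0\subset\Sigma$ such that
the sets $O_h$, for $h\in\Sigma_0$, cover $\Sigma$.

By Lemma~\ref{L_Flow}(\ref{L_Flow_3}), the trajectory of any $h'\in\cB$
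converges to a point of $\Sigma$. So it eventually remains in $O_h$ for some
$h\in\Sigma_0$. Hence $\Phi_n(h')\in W_h$ for some $n\in\N$. Since $\Phi_n$ is
a diffeomorphism from $\cP$ onto an open subset of $\cP$, each set
$\Phi_n^{-1}(W_h)$ is a $C^1$ submanifold of codimension greater than $d$.
These sets, for $n\in\N$ and $h\in\Sigma_0$, cover $\cB$.
\end{proof}

We now bound the length of a unitary modulo the center.

\begin{thm}\label{T_Length}
Let $X$ be a compact metrizable space with $\dim(X)\leq d<\infty$, let $E$ be
a vector bundle of rank $N$ over $X$, and set $B=\End(X,E)$. Then for every
$u\in\U_0(B)$ and every $\ep>0$, there are $f\in C(X,\R)$ and
$b_1,\ldots,b_p\in B_{\sa}$ such that
\[
u=e^{if}e^{ib_1}\cdots e^{ib_p}\andeqn\sum_{j=1}^p\|b_j\|<L(d,N)+\ep.
\]
\end{thm}

\begin{proof}
If $N=1$, then $u=e^{if}$ for some $f$. So assume $N\geq2$. Write
$u=e^{ia_1}\cdots e^{ia_m}$ with $m\geq2$, $a_j\in B_{\sa}$, and
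$\|a_j\|<\frac14$. Let $f_j\in C(X,\R)$ be the normalized fiberwise trace of
$a_j$. Set $f=\sum_jf_j$ and $h_j=a_j-f_j$. Then
\[
u=e^{if}e^{ih_1}\cdots e^{ih_m}\andeqn\|h_j\|<\tfrac12.
\]

Let $\mathcal{S}$ be the real Banach space of $m$-tuples of selfadjoint
elements of $B$ with fiberwise trace zero. Thus
$h=(h_1,\ldots,h_m)\in\mathcal{S}$. Cover $X$ by finitely many closed sets
over which $E$ is unitarily trivial. For each such set $X'$, restriction is a
surjective, hence open, linear map $\mathcal{S}\to C(X',\fh^m)$. By
Lemma~\ref{L_Bad}, the set $\cB$ is covered by countably many compact sets to
which Lemma~\ref{L_GenPos} applies. The Baire Category Theorem now shows that
the tuples which avoid $\cB$ at every point, in each of the chosen
trivializations, are dense in $\mathcal{S}$. Choose such a tuple $h'$, so
close to $h$ that $\|h_j'\|<1$ for all $j$ and
\begin{equation}\label{Eq_Perturb}
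e^{ih_1}\cdots e^{ih_m}=e^{ih_1'}\cdots e^{ih_m'}e^{ib}
\end{equation}
for some $b\in B_{\sa}$ with $\|b\|<\frac{\ep}{2}$.

By Lemma~\ref{L_Flow}(\ref{L_Flow_2}), applying $\Phi_s$ in each fiber gives a
well defined element $\Phi_s(h')\in\mathcal{S}$, with the same product of
exponentials as $h'$. The sets
\[
\Big\{x\in X\colon m|\Phi_s(h')(x)|<L(d,N)+\frac{\ep}{2}\Big\}
\]
are open. They increase with $s$ by Lemma~\ref{L_Flow}(\ref{L_Flow_1}), and
they cover $X$ because $h'$ avoids $\cB$. So one of them is equal to $X$. For
this value of $s$, set $(b_1,\ldots,b_m)=\Phi_s(h')$. Then
$\sum_{j=1}^m\|b_j\|<L(d,N)+\frac{\ep}{2}$. By~(\ref{Eq_Perturb}), we finish
by taking $p=m+1$ and $b_p=b$.
\end{proof}

\begin{cor}\label{C_Homog}
Let $X$, $E$, $d$, and $N$ be as in Theorem~\ref{T_Length}. Then
\[
\cer\big(\End(X,E)\big)\leq\Big\lfloor\frac{L(d,N)}{\pi}\Big\rfloor+1
\leq\frac{d}{N}+3.
\]
\end{cor}

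\begin{proof}
Set $q=\lfloor L(d,N)/\pi\rfloor+1$, and choose $\mu<\pi$ with
$q\mu>L(d,N)$. By Theorem~\ref{T_Length} and Lemma~\ref{L_Short}, every
unitary in the identity component has the form
$e^{if}e^{ih_1}\cdots e^{ih_q}$, with $f$ central. Replace the first two
factors with $e^{i(f+h_1)}$.
\end{proof}

\begin{thm}\label{T_AH}
Let $A$ be the limit of a unital AH~system with dimension-rank ratio
$\delta<\infty$. Then $\cer(A)\leq\lfloor\delta\rfloor+3$.
\end{thm}

\begin{proof}
Let $(A_n)_{n\in\Nz}$ be the system, and let $\varphi_{\infty,n}\colon A_n\to
A$ be the canonical maps. Set $q=\lfloor\delta\rfloor+3$. Since $\delta+2<q$,
there are $\delta'>\delta$ and $\mu<\pi$ with $\pi(\delta'+2)<q\mu$.

Let $u\in\U_0(A)$. Write $u$ as a product of exponentials and approximate the
exponents. This shows that, for all sufficiently large $n$, there are
$v\in\U_0(A_n)$ and $b\in A_{\sa}$ such that
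\[
u=\varphi_{\infty,n}(v)e^{ib}\andeqn\|b\|<\pi-\mu.
\]
Choose such an $n$ for which every summand $\End(X,E)$ of $A_n$ satisfies
$\dim(X)<\delta'\,\rank(E)$. Applying Theorem~\ref{T_Length} and
Lemma~\ref{L_Short} in each summand, we get
$v=e^{if}e^{ih_1}\cdots e^{ih_q}$, with $f$ selfadjoint and central in $A_n$,
and with $h_j\in(A_n)_{\sa}$ of norm at most $\mu$. Now
$e^{if}e^{ih_1}=e^{i(f+h_1)}$. Also, $\varphi_{\infty,n}(e^{ih_q})e^{ib}$ is a
single exponential, by Lemma~\ref{L_Short}. Since $q>1$, it follows that $u$
is a product of $q$ exponentials.
\end{proof}

\section{Examples}\label{Sec_Ex}

It remains to choose the parameters in Construction~\ref{Ctn}. Rapid growth of
the sequence $(K_n)$ gives infinite exponential rank.

\begin{thm}\label{T_Infinite}
There is a simple separable unital AH~algebra $A$, with a unique tracial
state, which has the following property. Let $q\in M_s(A)$ be a nonzero
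projection, and set $B=qM_s(A)q$. Then:
\begin{enumerate}
\item\label{T_Infinite_1}
For every $k\in\N$, there is $u\in\U_0(B)$ such that
$\|u-e^{a_1}\cdots e^{a_k}\|\geq1$ for all $a_1,\ldots,a_k\in B$.
\item\label{T_Infinite_2}
$\cer(B)=\infty$.
\end{enumerate}
In particular, $\cer(A)=\infty$.
\end{thm}

\begin{proof}
In Construction~\ref{Ctn}, take $X_0$ to be a point, $E_0=\C$, and $K_n=8^n$.
By Lemma~\ref{L_Basic}(\ref{L_Basic_1}), the algebra $A$ is simple and has a
unique tracial state.

By Lemma~\ref{L_Basic}(\ref{L_Basic_2}), the algebra $B$ is also given by
Construction~\ref{Ctn}. Let $X_n'$, $r_n'$, and $K_n'$ denote its data. Then
$r_n'=2^nr_0'$, $K_n'\geq8^n$, and $\dim(X_n')\geq2\cdot8^{n-1}$ for
$n\geq1$. Given $k$, for all sufficiently large $n$ we therefore have
\[
r_n'\geq2,\qquad\dim(X_n')\geq6k(r_n')^2+1,\andeqn
K_j'\geq2k\,r_n'r_j'\quad\mbox{for all $j\geq n$.}
\]
Any $k$ elements of $B$ lie in the span of their $2k$ real and imaginary
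parts. So~(\ref{T_Infinite_1}) follows from Theorem~\ref{T_Lower}, with
$l=2k$. Part~(\ref{T_Infinite_2}) follows from~(\ref{T_Infinite_1}).
\end{proof}

If $K_n$ is proportional to $r_n$, then both of our bounds apply.

\begin{thm}\label{T_Finite}
For every $k\in\N$, there is a simple separable unital AH~algebra $A$, with a
unique tracial state, such that:
\begin{enumerate}
\item\label{T_Finite_1}
$A$ is the limit of a unital AH~system with dimension-rank ratio $4k$.
\item\label{T_Finite_2}
$k+1\leq\cer(A)\leq4k+3$.
\end{enumerate}
\end{thm}

\begin{proof}
In Construction~\ref{Ctn}, take $X_0=S^{24k+1}$, let $E_0$ be the trivial
bundle of rank $2$, and set $K_n=2kr_n$. Simplicity and uniqueness of the
tracial state again come from Lemma~\ref{L_Basic}(\ref{L_Basic_1}). We have
$r_n=2^{n+1}$ and
\[
\dim(X_n)=24k+1+4k\sum_{j=0}^{n-1}r_j=24k+1+4k(r_n-2).
\]
This proves~(\ref{T_Finite_1}). The first inequality in~(\ref{T_Finite_2}) is
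Theorem~\ref{T_Lower}, with $n=0$ and $l=k$. The second is
Theorem~\ref{T_AH}.
\end{proof}

\begin{cor}
The exponential rank takes infinitely many finite values, as well as the value
$\infty$, on simple separable unital AH~algebras with a unique tracial state.
\end{cor}

\begin{proof}
Combine Theorem~\ref{T_Infinite} and Theorem~\ref{T_Finite}.
\end{proof}

\begin{rmk}
The unitary used for the lower bound in Theorem~\ref{T_Finite} lies in
$\U_0(A_0)$. So $\cer(A_n)\geq k+1$ for every building block $A_n$ of that
system. Thus Corollary~\ref{C_Homog}, like Theorem~\ref{T_AH}, is
asymptotically sharp up to a factor of at most~$4$.
\end{rmk}

\section{Open problems}\label{Sec_Open}

Theorem~\ref{T_Finite} locates the exponential rank only within an interval.

\begin{qst}
Is each of the symbols $2,\,2+\ep,\,3,\,3+\ep,\ldots$ the exponential rank of
some simple unital C*-algebra?
\end{qst}

\begin{qst}
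What is the infimum of the numbers $c$ for which there is a constant $c'$ such
that $\cer(A)\leq c\,\delta+c'$ whenever $A$ is the limit of a unital
AH~system with dimension-rank ratio $\delta$? By our results, it lies in
$\big[\frac14,1\big]$.
\end{qst}

The proof of Theorem~\ref{T_AH} uses the fibers of the building blocks in an
essential way. It would be desirable to have an intrinsic version.

\begin{qst}
Is there a constant $c$ such that the exponential rank of every unital
C*-algebra is at most $c$ times its topological stable rank?
\end{qst}

\end{document}
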